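\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[height=22.7cm,width=17cm,hmarginratio={1:1}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\kk}{{\mathbf k}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ee}{{\mathrm e}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{On enumeration of hypermaps in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
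Hypermaps with $d$ darts are the degree $d$ covers of the complex projective line branched over three points. Their counterparts in characteristic $p$, the tame covers, are counted by the same numbers when $d<p$, but not when $d\ge p$. In this paper, for any odd prime $p$ and any $d<2p$, we derive an explicit formula for the number of tame covers, with arbitrary ramification, of a generic pointed curve of any genus. It is the Frobenius character formula, with each block of $p$ characters of $S_d$ replaced by $p-1$ functions attached to the critical points of a polynomial. We also prove that a random hypermap with $d$ darts has good reduction at a prime $p\in(d/2,d]$ with probability tending to $1/\ee$.
\end{abstract}

\maketitle

\section{Introduction}\label{section1}

A {\it hypermap} with $d$ darts is a triple $(\sigma_0,\sigma_1,\sigma_2)$ of elements of $S_d$ with product the identity. It is an {\it $l$-hypermap} if all cycles of $\sigma_1$ have length~$l$, so that $2$-hypermaps are ribbon graphs. Counting these objects is a classical problem in combinatorics, random matrix theory and geometry (cf.~e.g.~\cite{DM,HZ,LZ}). Closed formulas with one face are due to Harer--Zagier~\cite{HZ} and Zagier~\cite{Zagier}. For any number of faces, explicit formulas were given by Dubrovin--Yang~\cite{DY} for $l=2$ and by Huang--Yang~\cite{HY} for all~$l$.

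By the Riemann existence theorem, hypermaps are covers of $\PP^1$ branched over $0,1,\infty$, and all the above numbers are built from Hurwitz numbers. For partitions $\mu_1,\dots,\mu_r$ of $d$, let $H_\gamma(\mu_1,\dots,\mu_r)$ be the number of degree $d$ covers of a complex curve of genus $\gamma$ that have ramification $\mu_i$ over the $i$th of $r$ given points and no other ramification. Covers may be disconnected, and are always counted with weight $1/|\Aut|$. The Frobenius formula (see~\cite[Appendix]{LZ}) reads
\beq\label{Frob}
H_\gamma(\mu_1,\dots,\mu_r)=\sum_{\lambda\vdash d}\Bigl(\frac{d!}{\chi_\lambda(1)}\Bigr)^{2\gamma-2+r}\prod_{i=1}^r\frac{\chi_\lambda(\mu_i)}{z_{\mu_i}},
\eeq
where $\chi_\lambda$ are the irreducible characters of $S_d$, and $z_\mu$ is the order of the centralizer of a permutation of cycle type~$\mu$.

The same counting problem can be posed in characteristic $p$. Call a partition {\it tame} if none of its parts is divisible by~$p$. For $2\gamma-2+r>0$ and tame $\mu_i$, let $H^{(p)}_\gamma(\mu_1,\dots,\mu_r)$ be the corresponding number of covers of the geometric generic $r$-pointed curve of genus $\gamma$ in characteristic~$p$. We set it equal to $0$ if some $\mu_i$ is not tame. For $(\gamma,r)=(0,3)$ it counts tame Belyi maps over $\overline{\FF}_p$. Fix a place of $\overline{\QQ}$ above~$p$. A hypermap has {\it good reduction at $p$} if its Belyi map extends to a tame cover over the valuation ring. By Grothendieck's theory~\cite[Exp.~XIII]{SGA1}, $H_0^{(p)}(\mu_1,\mu_2,\mu_3)$ is the number of hypermaps with these cycle types that have good reduction. The same theory gives $H^{(p)}_\gamma\le H_\gamma$, with equality if $d<p$.

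For $d\ge p$ there is no description of tame covers by permutations, and to our knowledge no general formula has been found. Covers of genus zero with a single ramification point over each branch point were studied by Osserman~\cite{Oss1,Oss2}, in connection with work of Mochizuki~\cite{Moch2}. Bouw and Osserman~\cite{BO} computed some three- and four-point numbers of degree $p$ and genus zero, using the theory of stable reduction of Raynaud~\cite{Ray} and Wewers~\cite{Wew}. For Galois covers whose group has a normal Sylow $p$-subgroup we refer to~\cite{PS}.

In this paper we solve the problem for all $d<2p$. Throughout, $p$ is an odd prime and $p\le d<2p$. A Young diagram $\lambda\vdash d$ either has no hook of length~$p$, and is then called a {\it core}, or arises from a unique $\kappa\vdash d-p$ by adding a rim hook of $p$ boxes. Each $\kappa$ gives exactly $p$ diagrams $\lambda$, which form a {\it block}~\cite{JK}. Let $\varepsilon_{\lambda/\kappa}=(-1)^{\text{rows}-1}$ be the sign of the rim hook and $c_{\lambda/\kappa}$ the content of its middle box. With $\lambda$ running over the block, define
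\beq\label{defPi}
\Pi_\kappa(w):=\prod_\lambda(w-c_{\lambda/\kappa}),\qquad
E_\kappa(w;\mu):=\sum_\lambda\frac{\varepsilon_{\lambda/\kappa}\,\chi_\lambda(\mu)}{w-c_{\lambda/\kappa}}.
\eeq
The roots of $\Pi_\kappa$ are distinct integers, so $\Pi_\kappa'$ has $p-1$ distinct real roots. For each such root $w$ define the class function
\beq
\chi_{\kappa,w}(\mu):=\Bigl(\sum_\lambda\frac1{(w-c_{\lambda/\kappa})^2}\Bigr)^{-1/2}E_\kappa(w;\mu).
\eeq
Let $\mathcal I_p(d)$ be the set consisting of all the $\chi_{\kappa,w}$ and of the characters $\chi_\lambda$ of the cores.

The following three theorems will be proved in Section~\ref{proofs}.

\begin{theorem}\label{main}
For $p\le d<2p$, $2\gamma-2+r>0$ and any partitions $\mu_1,\dots,\mu_r$ of $d$, we have
\beq\label{Frobp}
H^{(p)}_\gamma(\mu_1,\dots,\mu_r)=\sum_{\chi\in\mathcal I_p(d)}\Bigl(\frac{d!}{\chi(1)}\Bigr)^{2\gamma-2+r}\prod_{i=1}^r\frac{\chi(\mu_i)}{z_{\mu_i}}.
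\eeq
\end{theorem}

\begin{remark}
The set $\mathcal I_p(d)$ has as many elements as $S_d$ has irreducible representations in characteristic~$p$, but the $\chi_{\kappa,w}$ are not Brauer characters. The numbers of connected covers are obtained from~\eqref{Frobp} by taking the logarithm of the generating series. In particular, Theorem~\ref{main} decides which tame ramification data of degree $d<2p$ occur on a generic curve.
\end{remark}

For covers of the line the critical points can be eliminated. Write $h_\lambda=|\lambda|!/\chi_\lambda(1)$ for the product of the hook lengths, and $[w^{-1}]$ for the coefficient of $w^{-1}$ in the expansion at $w=\infty$.

\begin{theorem}\label{residue}
For $p\le d<2p$ and $r\ge3$, we have
\beq\label{bad}
\bigl(H_0-H_0^{(p)}\bigr)(\mu_1,\dots,\mu_r)=\sum_{\kappa\vdash d-p}(p\,h_\kappa)^{r-2}\,[w^{-1}]\,\frac{\Pi_\kappa(w)^{r-1}}{\Pi_\kappa'(w)}\prod_{i=1}^r\frac{E_\kappa(w;\mu_i)}{z_{\mu_i}}.
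\eeq
For $r=3$ this is the number of hypermaps with the given cycle types that have bad reduction at~$p$.
\end{theorem}

The four-point formula of~\cite{BO} is a special case of~\eqref{bad}; see Section~\ref{compute}. Summing over all cycle types, we get a limit law.

\begin{theorem}\label{limit}
Choose a connected rooted hypermap with $d$ darts uniformly at random. As $d\to\infty$, the probability that it has good reduction at $p$ tends to $1/\ee$, uniformly over the primes $p\in(d/2,d]$. More generally, for fixed $r\ge3$,
\beq\label{ratio}
\sum_{\mu_1,\dots,\mu_r\vdash d}H_0^{(p)}(\mu_1,\dots,\mu_r)\Big/\sum_{\mu_1,\dots,\mu_r\vdash d}H_0(\mu_1,\dots,\mu_r)\longrightarrow \ee^{2-r}.
\eeq
\end{theorem}

The proof of Theorem~\ref{main} has a geometric part and an algebraic part. We first show that a tame cover of degree $d<2p$ stays separable when the base curve degenerates totally. Such a statement was obtained in~\cite{BO} for many of the four-point covers considered there. Our proof is a maximum principle for the different. It is inspired by the different function of Cohen--Temkin--Trushin~\cite{CTT}, its refinement by Brezner--Temkin~\cite{BT}, and the deformation data of~\cite{Wew}. It follows that the numbers $H^{(p)}_\gamma$ come from a Frobenius algebra, in which a transposition acts by a truncation of the cut-and-join operator~\cite{Goulden}. The $\chi_{\kappa,w}$ are eigenvectors of this operator with simple eigenvalues. The remaining eigenvalues can be multiple, and there we determine the algebra by a rigidity argument.

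In Section~\ref{degeneration} we study degenerations of tame covers. Section~\ref{symmetric} contains the preparations on symmetric functions, and Section~\ref{proofs} the proofs of the theorems. Explicit computations, including the case of $l$-hypermaps, are given in Section~\ref{compute}.

\section{Degenerations of tame covers}\label{degeneration}

Let $K$ be a complete algebraically closed field of characteristic $p$ with a nontrivial real valuation $\operatorname{val}$ and residue field~$\kk$. Let $(C,x_1,\dots,x_r)$ be a smooth pointed curve over $K$. We assume that it is {\it totally degenerate}: each component of the normalization of its stable reduction is a line with exactly three special points.

Let $f:X\to C$ be a cover that is tame over the $x_i$ and \'etale elsewhere. By simultaneous semistable reduction~\cite[\S5]{ABBR}, $f$ extends to a finite morphism $\mathcal X\to\mathcal C$ of semistable models with the following properties. The components of the special fibres are smooth. The $x_i$ and their preimages specialize to distinct smooth points, called marked. The nodes of $\mathcal X_\kk$ are exactly the points above the nodes of $\mathcal C_\kk$. We say that $f$ has {\it admissible reduction} if on every component of $\mathcal X_\kk$ it is separable, tame, and \'etale away from the nodes and marked points.

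\begin{lemma}\label{notexact}
Let $F\in\kk[x]$ have degree $n\le p$ and at least two distinct roots. Then $1/F$ is not the derivative of a rational function.
\end{lemma}
\begin{proof}
Otherwise $1/F$ has no residues. Its poles have order less than $p$, so its partial fraction expansion can be integrated term by term. This gives $1/F=R'$ with $R(\infty)=0$ and $\deg R\le n-2$. Then $R$ vanishes at $\infty$ to some order $j$ with $1\le j\le n-2<p$. Hence $R'$ vanishes there to order exactly $j+1<n$, a contradiction.
\end{proof}

\begin{prop}\label{admissible}
If $\deg f<2p$, then $f$ has admissible reduction.
\end{prop}
\begin{proof}
We may assume that $X$ is connected. Let $\omega^{\log}$ denote the relative dualizing sheaf twisted by the marked sections. Pull-back of forms defines a section $\theta$ of the line bundle $\mathcal L=\omega^{\log}_{\mathcal X}\otimes(f^*\omega^{\log}_{\mathcal C})^{-1}$. Since $f$ is tame, $\theta$ has no zero on the generic fibre.

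For a component $Y$ of $\mathcal X_\kk$, let $\delta(Y)\ge0$ be the valuation of $\theta$ along $Y$. Let $\theta_Y$ be the restriction to $Y$ of $\theta$ divided by a constant of valuation $\delta(Y)$. It has no zeros or poles at smooth points of $\mathcal X_\kk$. Consider a node $zz'=\varpi$ joining $Y$ to $Y'$, where $z$ is the coordinate on $Y$. Locally $\theta$ is a constant times $z^n$ times a unit, so at this node
\beq\label{node}
\ord\theta_Y=n,\qquad \ord\theta_{Y'}=-n,\qquad \delta(Y')=\delta(Y)+n\operatorname{val}\varpi .
\eeq
We have $\delta(Y)=0$ exactly when $f|_Y$ is separable. If all $\delta(Y)$ vanish, then $\theta$ has no zero at all, and this says that the reduction is admissible.

Suppose instead that $\delta(Y)>0$ is maximal, and put $D=f(Y)$. The map $Y\to D$ is inseparable of degree less than $2p$, hence purely inseparable of degree~$p$. As $D$ is rational, it has the form $t=x^p$ in suitable coordinates. Call a point of $D$ {\it inessential} if it is an unmarked smooth point of $\mathcal C_\kk$, or a node that cuts off a tree of rational curves without marked points. Since $C$ is totally degenerate, at most three points of $D$ are essential. We choose the coordinates so that they are among $0,1,\infty$.

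Write $\theta_Y(dt)=\Omega(x)\,dx$, and put
$$
m_a=p-1-\ord_a\Omega\quad(a\in\kk),\qquad m_\infty=\deg\Omega-(p-1),
$$
where $\deg\Omega$ denotes the order of growth of $\Omega$ at $\infty$. At a node or marked point $a$, the local generators $dt/(t-a^p)$ and $dx/(x-a)$ show that $m_a=-\ord_a\theta_Y$, and likewise at $\infty$. At every other point $m_a=p-1$. We claim:
\begin{itemize}
\item[(i)] $m_a\ge0$ for all $a\in Y$;
\item[(ii)] $m_a\ge p-1$ if $a$ lies above an inessential point;
\item[(iii)] $\Omega$ is the derivative of a rational function.
\end{itemize}

Claim (i) follows from~\eqref{node} and the maximality of $\delta(Y)$.

For (ii) we may assume that $f(a)$ is a node cutting off a tree $T$. Let $T'$ be the connected component of $f^{-1}(T)$ through~$a$. Suppose that it has arithmetic genus $g'$, has degree $d'$ over $T$, and meets the rest of $\mathcal X_\kk$ in $N$ nodes. Then $d'\ge p$ and $N\ge1$. Since $\omega^{\log}_{\mathcal C}$ has degree $-1$ on $T$, we get
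$$
\deg\mathcal L|_{T'}=(2g'-2+N)+d'\ge p-1 .
$$
We compute this degree again by adding up the orders of $\theta$ on the components of $T'$. By~\eqref{node} the interior nodes cancel, and $a$ contributes $m_a$. The other $N-1$ nodes lie on components of degree less than $p$ over~$D$. These are separable and tame, so they contribute~$0$. This proves~(ii).

For (iii), lift $x$ and $t$ to rational functions on $X$ and $C$. The elements $1,x,\dots,x^{p-1}$ form a basis of $K(X)$ over $K(X)^p$, and their reductions form a basis of $\kk(Y)$ over $\kk(Y)^p$. Write $t=\sum_{i=0}^{p-1}b_i^px^i$. Then $dt=\sum_{i\ge1}i\,b_i^px^{i-1}dx$. Divide $b_1,\dots,b_{p-1}$ by a constant so that their least valuation along $Y$ is $0$, and reduce. We find that $\Omega$ is a constant multiple of the derivative of $\sum_{i\ge1}\bar b_i^{\,p}x^i$.

By (iii), $\deg\Omega\ne p-1$, so (i) gives $m_\infty\ge1$. The function $\Omega/(x(x-1))^p$ is also a derivative. By (i) it has poles at $0$ and $1$, and by (ii) it has no finite zero. So it equals $1/F$ for a polynomial $F$ of degree $p+1-m_\infty\le p$ that vanishes at $0$ and~$1$. This contradicts Lemma~\ref{notexact}.
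\end{proof}

\begin{remark}
The bound $2p$ cannot be improved in general. Let $p\equiv3\pmod4$, and let $X_a$ be the curve $y^4=x(x-a)(x-1)^3$ with $a$ generic. As $a\to1$ it degenerates to two rational curves, so it is ordinary. Hence it has an \'etale $(\ZZ/p)^2$-cover on which $\ZZ/4$ acts by a rotation. The group $(\ZZ/p)^2\rtimes\ZZ/4$ acts faithfully on $2p$ points, so we obtain a tame cover of $\PP^1$ of degree $2p$. As $a\to0$, the curve $X_a$ degenerates to two supersingular elliptic curves meeting at two points. This curve has no connected \'etale $(\ZZ/p)^2$-cover, so the reduction is not admissible.
\end{remark}

\begin{prop}\label{gluing}
Let $d<2p$. Let $\Gamma$ be a connected trivalent graph of genus $\gamma$ with $r$ legs, labelled by tame partitions $\mu_1,\dots,\mu_r$ of~$d$. Then
\beq\label{graphsum}
H^{(p)}_\gamma(\mu_1,\dots,\mu_r)=\sum\ \prod_{\rm edges}z_\nu\prod_{\rm vertices}H_0^{(p)}(\nu,\nu',\nu''),
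\eeq
where the sum is over all labellings of the internal edges by tame partitions $\nu$ of $d$, and $\nu,\nu',\nu''$ are the labels at a vertex.
\end{prop}
\begin{proof}
The graph $\Gamma$ defines a point of $\overline{\mathcal M}_{\gamma,r}$. Take a connected \'etale neighbourhood of it and a real valuation of its function field centred at this point. Let $K$ be the completed algebraic closure. Over $K$ the generic curve is totally degenerate with dual graph~$\Gamma$. The number of tame covers does not change under extension of algebraically closed fields~\cite[Exp.~XIII]{SGA1}.

By Proposition~\ref{admissible}, all the covers to be counted have admissible reduction. By tame patching (\cite{Saidi}; see also \cite[\S3]{Moch1}, \cite[\S7]{ABBR}), the groupoid of such covers is equivalent to the groupoid of the following data: a tame cover of each three-pointed component of the stable reduction and, for each node, an isomorphism between the covers induced on the corresponding annulus from its two sides. There are $z_\nu$ such isomorphisms if both sides have ramification~$\nu$, and none if the ramifications differ. This gives~\eqref{graphsum}.
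\end{proof}

\section{Rim hooks and the cut-and-join operator}\label{symmetric}

Let $\Lambda=\bigoplus_n\Lambda_n$ be the ring of symmetric functions over $\RR$, with power sums $q_1,q_2,\dots$, orthonormal Schur functions $s_\lambda$, and $\la q_\mu,q_\nu\ra=z_\mu\delta_{\mu\nu}$ (see~\cite{Mac}). The {\it length} of an element is the largest $\ell(\mu)$ for which $q_\mu$ occurs in it. Put
$$
e_\mu=q_\mu/z_\mu,\qquad \one=e_{(1^d)}.
$$
Then $\la s_\lambda,e_\mu\ra=\chi_\lambda(\mu)/z_\mu$, and $\la y,\one\ra$ is the coefficient of $q_1^d$ in $y$. We identify $\Lambda_d$ with the centre of $\RR[S_d]$ by sending $e_\mu$ to the class sum, and denote the resulting product by~$*$. Its unit is $\one$, and $\la e_\mu*e_\nu,e_\rho\ra=H_0(\mu,\nu,\rho)$. The class of transpositions acts as the cut-and-join operator~\cite{Goulden}
$$
W=\frac12\sum_{a,b\ge1}\bigl((a+b)q_aq_b\partial_{a+b}+ab\,q_{a+b}\partial_a\partial_b\bigr),\qquad Ws_\lambda=c(\lambda)s_\lambda,
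$$
where $\partial_a=\partial/\partial q_a$ and $c(\lambda)$ is the sum of the contents of~$\lambda$. We also use the rational function
\beq\label{phi}
\phi_\lambda(u)=\prod_{\square\in\lambda}\frac{u-c(\square)-\frac12}{u-c(\square)+\frac12}=\prod_{i=1}^{s}\frac{u-a_i}{u+b_i}.
\eeq
Here $s$ is the size of the Durfee square, and $a_i,b_i$ are the half-integer Frobenius coordinates. The function $\phi_\lambda$ determines $\lambda$.

Let $V\subset\Lambda_d$ be the span of the $q_\mu$ with $\mu$ tame, and let $\pi$ be the orthogonal projection onto~$V$. Since $d<2p$, the space $V^\perp=q_p\Lambda_{d-p}$ is spanned by the vectors
$$
q_ps_\kappa=\sum_\lambda\varepsilon_{\lambda/\kappa}s_\lambda,\qquad\kappa\vdash d-p .
$$
In particular, the span $U$ of the Schur functions of the cores lies in~$V$. Put
$$
E_\kappa(w)=\sum_\lambda\frac{\varepsilon_{\lambda/\kappa}s_\lambda}{w-c_{\lambda/\kappa}},\qquad
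v_{\kappa,w}=\frac{E_\kappa(w)}{\|E_\kappa(w)\|}\quad\text{for }\Pi_\kappa'(w)=0 .
$$
Thus $\la v_{\kappa,w},q_\mu\ra=\chi_{\kappa,w}(\mu)$.

\begin{lemma}\label{spectrum}
The vectors $v_{\kappa,w}$ form an orthonormal basis of the orthogonal complement of $U$ in~$V$. They are eigenvectors of $\pi W$ with eigenvalues $c(\kappa)+pw$. These eigenvalues are irrational and pairwise distinct.
\end{lemma}
\begin{proof}
Since $c(\lambda)=c(\kappa)+p\,c_{\lambda/\kappa}$, we have
$$
\la E_\kappa(w),q_ps_\kappa\ra=\Pi'_\kappa(w)/\Pi_\kappa(w),\qquad (W-c(\kappa)-pw)E_\kappa(w)=-p\,q_ps_\kappa .
$$
So $v_{\kappa,w}$ lies in $V$ and has the stated eigenvalue. The operator $\pi W$ is symmetric on $V$, and each block contributes $p-1$ to $\dim V$. The first assertion follows.

Let $S=\{\kappa_i-i+\frac12\}_{i\ge1}$. Adding a rim hook moves some $y\in S$ to $y+p\notin S$, and then $c_{\lambda/\kappa}=y+p/2$. As $|\kappa|<p$, we have $S-p\subset S$, so the possible $y$ are the largest elements of $S$ in the $p$ classes modulo~$p$. Hence
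\beq\label{Piphi}
\Pi_\kappa(w)=\Pi_\emptyset(w)\,\frac{\phi_\kappa(w-p/2)}{\phi_\kappa(w+p/2)},\qquad \Pi_\emptyset(w)=\prod_{|j|\le(p-1)/2}(w-j),
\eeq
and $\Pi_\kappa\equiv w^p-w\pmod p$. So $\Pi'_\kappa$ has leading coefficient $p$ and is congruent to $-1$ modulo~$p$. By Eisenstein's criterion, applied to the reversed polynomial, it is irreducible over~$\QQ$. As $p-1\ge2$, its roots are irrational.

Suppose that $\kappa$ and $\kappa'$ give a common eigenvalue. By irreducibility,
$$
\Pi'_\kappa(w)=\Pi'_{\kappa'}\bigl(w+(c(\kappa)-c(\kappa'))/p\bigr).
$$
By~\eqref{Piphi} the roots of $\Pi'_\kappa$ and those of $\Pi'_{\kappa'}$ both sum to zero. Hence $c(\kappa)=c(\kappa')$, and $\Pi_\kappa-\Pi_{\kappa'}$ is constant. For $p\le5$ this gives $\kappa=\kappa'$, because the content sum separates the partitions of any $n\le5$. For $p\ge7$, \eqref{Piphi} gives $\phi_\kappa/\phi_{\kappa'}=1+O(u^{1-p})$. By~\eqref{phi} this ratio is a quotient of monic polynomials of degree at most $2\sqrt{p-1}<p-1$. So it equals $1$, and $\kappa=\kappa'$.
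\end{proof}

Let $\mathcal D_n$ be the space of finite or infinite sums of operators $q_\alpha\partial_\beta$ with $\ell(\alpha)+\ell(\beta)\le n$. All the operators used below are homogeneous. We have $\mathcal D_m\mathcal D_n\subset\mathcal D_{m+n}$, $[\mathcal D_m,\mathcal D_n]\subset\mathcal D_{m+n-2}$ and $W\in\mathcal D_3$. Therefore
$$
\mathcal E_m:=(p^{-1}\operatorname{ad}W)^m(q_p)\in\mathcal D_{m+1},\qquad \mathcal O_m:=[p\,\partial_p,\mathcal E_m]\in\mathcal D_m .
$$
For $|\kappa|<p$ these operators satisfy
\beq\label{EO}
E_\kappa(w)=\sum_{m\ge0}w^{-m-1}\mathcal E_ms_\kappa,\qquad \mathcal O_ms_\kappa=\Bigl(\sum_\lambda c_{\lambda/\kappa}^m\Bigr)s_\kappa .
\eeq

\begin{lemma}\label{reslemma}
We have
\beq\label{dimension}
\la E_\kappa(w),\one\ra=\frac1{p\,h_\kappa\Pi_\kappa(w)},\qquad \varepsilon_{\lambda/\kappa}h_\lambda=p\,h_\kappa\Pi'_\kappa(c_{\lambda/\kappa}).
\eeq
Moreover, for $r\ge3$ the tensor
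$$
B_{d,r}:=\sum_{\kappa\vdash d-p}(p\,h_\kappa)^{r-2}\,[w^{-1}]\,\frac{\Pi_\kappa(w)^{r-1}}{\Pi'_\kappa(w)}E_\kappa(w)^{\otimes r}
$$
satisfies
\beq\label{Bsplit}
B_{d,r}=\sum_{\lambda\ {\rm not\ a\ core}}h_\lambda^{r-2}s_\lambda^{\otimes r}-\sum_{\kappa,w}\la v_{\kappa,w},\one\ra^{2-r}\,v_{\kappa,w}^{\otimes r}.
\eeq
\end{lemma}
\begin{proof}
A term $q_\alpha\partial_\beta$ of $\mathcal E_m$ can produce $q_1^d$ only if $\alpha=(1^{p+|\beta|})$. This requires $m\ge p-1$, and for $m=p-1$ it requires $\beta=\emptyset$. So $\la E_\kappa(w),\one\ra=Ch_\kappa^{-1}w^{-p}+O(w^{-p-1})$, with $C$ independent of~$\kappa$. The left side is a rational function with denominator $\Pi_\kappa$, so it equals $C/(h_\kappa\Pi_\kappa)$. Taking residues gives $\varepsilon_{\lambda/\kappa}/h_\lambda=C/(h_\kappa\Pi'_\kappa(c_{\lambda/\kappa}))$. The case $\kappa=\emptyset$, $\lambda=(p)$ shows that $C=1/p$. This proves~\eqref{dimension}.

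The coefficient $[w^{-1}]$ is the sum of the finite residues. By~\eqref{dimension}, the residue at $c_{\lambda/\kappa}$ is $h_\lambda^{r-2}s_\lambda^{\otimes r}$. At a root of $\Pi'_\kappa$ we have $\|E_\kappa\|^2=-\Pi''_\kappa/\Pi_\kappa$, so the residue there is $-\la v_{\kappa,w},\one\ra^{2-r}v_{\kappa,w}^{\otimes r}$.
\end{proof}

Consider the generating series of hypermaps
$$
Z=\sum_{n\ge0}\sum_{\mu,\nu,\rho\vdash n}H_0(\mu,\nu,\rho)\,q_\mu\otimes q_\nu\otimes q_\rho=\sum_\lambda h_\lambda s_\lambda^{\otimes3},
$$
graded by~$n$. Call a series of this form {\it short} if each of its monomials of degree $n$ satisfies
$$
\ell(\mu)+\ell(\nu)+\ell(\rho)\le n+2 .
$$
The series $\log Z$ counts connected hypermaps, so it is short by the Riemann--Hurwitz formula.

\begin{lemma}\label{short}
Let $B=\sum_{d=p}^{2p-1}B_{d,3}$. Then $B/Z$ is short in degrees less than $2p$.
\end{lemma}
\begin{proof}
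By~\eqref{EO}, for $|\kappa|<p$ the series $p\,\Pi_\kappa^2/\Pi'_\kappa$ is the eigenvalue on $s_\kappa$ of
$$
w^{p+1}\exp\Bigl(-\sum_{m\ge1}\frac{\mathcal O_m}{m\,w^m}\Bigr)\Bigl(1+\sum_{m\ge1}\frac{\mathcal O_m}{p\,w^m}\Bigr)^{-1}=\sum_{j\ge0}w^{p+1-j}\,\Theta_j,\qquad\Theta_j\in\mathcal D_j .
$$
So in degrees less than $2p$,
$$
B=\sum_{j+(m_1+1)+(m_2+1)+(m_3+1)=p+2}(\mathcal E_{m_1}\Theta_j\otimes\mathcal E_{m_2}\otimes\mathcal E_{m_3})\,Z .
$$
The operator on the right raises the degree by~$p$. It is a sum of terms $q_\alpha\partial_\beta$ in the three sets of variables, with $\ell(\alpha)+\ell(\beta)\le p+2$.

Let $F_n$ be the degree $n$ part of $\log Z$. Then $Z^{-1}q_\alpha\partial_\beta Z$ is a sum of products $q_\alpha\prod_i\partial_{\beta_i}F_{n_i}$, where the nonempty multi-indices $\beta_i$ partition~$\beta$. Such a product has degree $p+\sum_in_i$. Its total length is at most
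$$
\ell(\alpha)+\sum_i\bigl(n_i+2-\ell(\beta_i)\bigr)\le\sum_in_i+\ell(\alpha)+\ell(\beta)\le\sum_in_i+p+2 .\qedhere
$$
\end{proof}

We now prepare the rigidity argument. Put $P(z)=\sum_{a\ge1}q_az^a$. For $i\ge1$ let $D_i$ be the derivation of $\Lambda$ given by
$$
D_iP=P^i\,zP',\qquad\text{that is,}\qquad D_iq_a=\frac a{i+1}\sum_{a_0+\dots+a_i=a}q_{a_0}\cdots q_{a_i}.
$$
Multiplying a permutation by an $(i+1)$-cycle creates at most $i$ new cycles. Equality holds exactly when one cycle is cut into $i+1$ arcs. Hence (cf.~\cite{LS})
\beq\label{top}
e_{(i+1,1^{d-i-1})}*q_\mu=D_iq_\mu+\text{terms of length less than }\ell(\mu)+i .
\eeq

\begin{lemma}\label{kernel}
Let $g\in\Lambda_d$ be a nonzero combination of monomials of the same length $\ell$, and let $k\ge2$.
\begin{itemize}
\item[(a)] If $\ell<d$ and $D_1g=\dots=D_{k-1}g=0$, then $\ell\ge k$.
\item[(b)] If $\ell=2$ and $d\ge2k+1$, then $D_{k-1}g\ne0$.
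\end{itemize}
\end{lemma}
\begin{proof}
(a) Since $D_iq_1=0$, we may set $q_1=1$. Give $q_a$ the weight $a-1$. Then $g$ has weight $d-\ell>0$, and ordinary degree at most $\ell$ in $q_2,q_3,\dots$. Put $t_j=[z^0]P(z)^{-j}$. This polynomial has weight $j$ and contains every monomial of weight $j$ with a nonzero coefficient. In particular, $t_1,t_2,\dots$ freely generate $\RR[q_2,q_3,\dots]$. We have
$$
D_it_j=-j\operatorname{res}_{z=0}P^{\,i-j-1}dP=-j\delta_{ij},
$$
so $g\in\RR[t_k,t_{k+1},\dots]$. It suffices to show that every element $g\neq 0$ of this subring that is homogeneous of positive weight has ordinary degree at least~$k$.

Let $t_j$ be the last variable that occurs in $g$. Then $\partial g/\partial t_j=-j^{-1}\partial g/\partial q_{j+1}$ lies in the same subring and has smaller degree. By induction we may assume that it is constant. Then $g$ is a nonzero multiple of $t_j$ plus products of at least two $t_i$ with $i\ge k$. The monomial $q_2^{k-1}q_{j-k+2}$ has weight $j$, and it is not a product of two monomials of weight at least~$k$. So it occurs in~$g$, and its degree is~$k$.

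(b) Write $g=\frac12\sum_{a=1}^{d-1}g_aq_aq_{d-a}$ with $g_a=g_{d-a}$, and put $u_a=(d-a)g_a$. The equation $D_{k-1}g=0$ says that $u_{a_0}+\dots+u_{a_k}=0$ whenever $a_0+\dots+a_k=d$ and all $a_i\ge1$. As $k\ge2$, this implies $u_a+u_b=u_{a+b-1}+u_1$ for $a+b-1\le d-k$. So $u_a$ is an affine function of $a$ for $1\le a\le d-k$, and necessarily $u_a=C((k+1)a-d)$ there. The symmetry $g_k=g_{d-k}$ gives $ku_k=(d-k)u_{d-k}$, that is, $Ckd(2k-d)=0$. Hence $C=0$ and $g=0$.
\end{proof}

\begin{prop}\label{rigidity}
Let $\mathcal B$ be an orthonormal basis of $U$ consisting of eigenvectors $v$ of $W$ with $\la v,\one\ra\ne0$. Suppose that
$$
\Delta=\sum_{v\in\mathcal B}\frac{v^{\otimes3}}{\la v,\one\ra}-\sum_{\lambda\ {\rm a\ core}}h_\lambda s_\lambda^{\otimes3}
$$
is short. Then $\Delta=0$, and each $v\in\mathcal B$ is a Schur function up to sign.
\end{prop}
\begin{proof}
For $x\in\Lambda_d$ define a symmetric operator $\Delta_x$ on $\Lambda_d$ by $\la\Delta_xy,y'\ra=\la\Delta,x\otimes y\otimes y'\ra$. The two sums in $\Delta$ give $\Delta_x=M'_x-M_x$, where both operators vanish on $U^\perp$. The $M'_x$ are diagonal in the basis $\mathcal B$. On $U$, the operator $M_x$ is multiplication $x*{}$. If $\Delta_u=0$, then $M_u=M'_u$ commutes with all $M_x$ and all $M_x'$. So $u*{}$ commutes with every $\Delta_x$.

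Let $\mathcal F_k$ be the span of the $e_\mu$ with $d-\ell(\mu)\le k$. We show by induction on $k$ that $\Delta_x=0$ for $x\in\mathcal F_k$. This is clear for $k=0$. It holds for $k=1$ because the $v$ are eigenvectors of~$W$.

Let $k\ge2$ and $x=e_\mu$ with $d-\ell(\mu)=k$. Suppose that the image $J$ of $\Delta_x$ is nonzero. By induction, $J$ is stable under multiplication by $\mathcal F_{k-1}$. It is orthogonal to $\one$, since $\Delta_\one=0$ and $\Delta$ is symmetric. In particular,
\beq\label{noSchur}
J\text{ contains no Schur function.}
\eeq

Let $\ell$ be the largest length of an element of $J$. Then $\ell<d$, as $J\perp\one$. By~\eqref{top}, the part of length $\ell$ of any element of $J$ is annihilated by $D_1,\dots,D_{k-1}$. So Lemma~\ref{kernel}(a) gives $\ell\ge k$. Choose $\rho$ of length $\ell$ such that $q_\rho$ is not orthogonal to $J$. Then $y=\Delta_xq_\rho$ is a nonzero element of~$J$. Since $\Delta$ is short, $y$ has length at most
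$$
(d+2)-(d-k)-\ell=k+2-\ell\le2 .
$$

By the Murnaghan--Nakayama rule, $y$ is a combination of Schur functions whose Durfee squares have size at most the length of~$y$. For $j\le k-1$, the $j$th power sum of the Jucys--Murphy elements lies in $\mathcal F_{k-1}$, and it acts on $s_\lambda$ by $\sum_{\square\in\lambda}c(\square)^j$ (see~\cite{Jucys}). If these eigenvalues separate the Schur functions occurring in $y$, then $J$ contains one of them, contrary to~\eqref{noSchur}. They do separate them in the following cases.
\begin{itemize}
\item[(1)] $y$ has length $1$. Distinct hooks have distinct content sums.
\item[(2)] $k\ge4$. If $\lambda,\lambda'$ have the same eigenvalues for $j\le3$, then $\phi_\lambda/\phi_{\lambda'}=1+O(u^{-5})$. By~\eqref{phi} this is a quotient of monic polynomials of degree at most $4$, so $\lambda=\lambda'$.
\item[(3)] $k\le3$ and $d\le2k$. For $d\le5$ the content sum suffices. For $d=6$ it fails only on the pair $(4,1,1),(3,3)$ and on the conjugate pair, where the sums of squared contents are $19$ and $7$.
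\end{itemize}
In the remaining case $y$ has length $2$, so that $\ell=k$, and $d\ge2k+1$. By Lemma~\ref{kernel}(b) and~\eqref{top}, multiplying $y$ by the class of $k$-cycles gives an element of $J$ of length $k+1$. This contradicts $\ell=k$.

Thus $\Delta=0$. Each $v\in\mathcal B$ is then a joint eigenvector of the whole centre, hence $\pm s_\lambda$ for some~$\lambda$.
\end{proof}

\section{Proof of Theorems~\ref{main}, \ref{residue} and~\ref{limit}}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Define a commutative product $\circ$ on $V$ by $\la e_\mu\circ e_\nu,e_\rho\ra=H_0^{(p)}(\mu,\nu,\rho)$. Connected tame covers of $\PP^1$ branched over two points are cyclic, so $\one$ is a unit for~$\circ$. Proposition~\ref{gluing}, applied to the trees with four legs, shows that $\circ$ is associative.

The multiplication operators are symmetric and commute, so they have a common orthonormal eigenbasis $\{v\}$. It satisfies $v\circ v'=0$ for $v\ne v'$. Expanding the unit in this basis gives $\la v,\one\ra\neq0$ and $v\circ v=v/\la v,\one\ra$. A trivalent graph of genus $\gamma$ with $r$ legs has $2\gamma-2+r$ vertices. So~\eqref{graphsum} becomes
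\beq\label{TQFT}
H^{(p)}_\gamma(\mu_1,\dots,\mu_r)=\sum_v\la v,\one\ra^{2-2\gamma-r}\prod_{i=1}^r\la v,e_{\mu_i}\ra .
\eeq
Both sides vanish if some $\mu_i$ is not tame. It remains to identify the vectors $v$, up to sign, with the $v_{\kappa,w}$ and the Schur functions of the cores.

Consider a three-point cover with simple branching over one point and tame partitions over the other two. By the Riemann--Hurwitz formula, its component that contains the simple ramification point has genus $0$, and has three points in total over the other two branch points. Up to a choice of coordinates it is therefore $x\mapsto x^a(1-x)^b$. When $p\nmid 2ab(a+b)$, this map has the same ramification and automorphisms in characteristic $p$ as in characteristic~$0$. The other components are cyclic. Hence the class of transpositions acts on $(V,\circ)$ by $\pi W$.

On $U$ this operator equals $W$ and has integer eigenvalues. By Lemma~\ref{spectrum}, the basis $\{v\}$ thus consists of the $\pm v_{\kappa,w}$ and of an orthonormal basis $\mathcal B$ of $U$ formed by eigenvectors of~$W$. Let $Z^{(p)}$ be defined like $Z$, with $H_0^{(p)}$ in place of $H_0$. By~\eqref{TQFT} and~\eqref{Bsplit}, the degree $d$ part of $Z^{(p)}-Z+B$ is the tensor $\Delta$ of Proposition~\ref{rigidity}.

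The series $\log Z$ and $\log Z^{(p)}$ count connected covers. Both are short, and they agree in degrees less than~$p$. Therefore, in degrees less than $2p$,
$$
(Z^{(p)}-Z)/Z=\log Z^{(p)}-\log Z
$$
is short. By Lemma~\ref{short}, so is $(Z^{(p)}-Z+B)/Z$. We now argue by induction on $d$. If $Z^{(p)}-Z+B$ vanishes in degrees less than $d$, then its degree $d$ part $\Delta$ is unchanged on dividing by $Z$. So $\Delta$ is short. Proposition~\ref{rigidity} gives $\Delta=0$ and identifies $\mathcal B$. Formula~\eqref{TQFT} is now~\eqref{Frobp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{residue}]
Subtract~\eqref{Frobp} from~\eqref{Frob}, with $\gamma=0$. The terms of the cores cancel. By~\eqref{Bsplit}, the difference is $\la B_{d,r},e_{\mu_1}\otimes\dots\otimes e_{\mu_r}\ra$, which is the right side of~\eqref{bad}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{limit}]
We have $\sum_\mu e_\mu=s_{(d)}$. So the denominator in~\eqref{ratio} is $(d!)^{r-2}$, and by~\eqref{TQFT} the ratio equals
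\beq\label{sumxi}
\sum_v\alpha_v\,\xi_v^{\,r-2},\qquad \alpha_v=\la v,s_{(d)}\ra^2,\quad \xi_v=\frac{\la v,s_{(d)}\ra}{d!\,\la v,\one\ra}.
\eeq
Clearly $\sum_v\alpha_v\le1$. The number $d!\,\xi_v$ is an eigenvalue of $\circ$-multiplication by $\pi s_{(d)}$. In the basis $e_\nu$ this operator has nonnegative entries. Since $H_0^{(p)}\le H_0$, they are bounded by the entries of $s_{(d)}*{}$, whose spectral radius is $d!$. Hence $|\xi_v|\le1$. It therefore suffices to find one $v$ with $\alpha_v\to1$ and $\xi_v\to1/\ee$.

Take $\kappa=(d-p)$, whose block contains $(d)$. Let $c_0=c_{(d)/\kappa}$. By~\eqref{Piphi}, the other roots of $\Pi_\kappa$ are $c_0-a$ with $a\in A:=\{d-p+1,\dots,d\}\setminus\{p\}$. Let $w=c_0-y$ be the largest critical point, so that $0<y<a_1:=\min A$. Put $\beta_a=y/(a-y)$. The equation $\Pi'_\kappa(w)=0$ reads $\sum_{a\in A}\beta_a=1$. For $v=v_{\kappa,w}$, \eqref{dimension} gives
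$$
\alpha_v=\Bigl(1+\sum_{a\in A}\beta_a^2\Bigr)^{-1},\qquad \xi_v=\prod_{a\in A}\Bigl(1-\frac ya\Bigr)=\prod_{a\in A}\frac1{1+\beta_a}.
$$
The $j$th smallest element of $A$ is at most $a_1+j$. Therefore
$$
1\ge\sum_{a\in A}\frac ya\ge\frac y{a_1}\sum_{j=1}^{p-1}\frac{a_1}{a_1+j}\ge\frac y{a_1}\sum_{j=1}^{p-1}\frac1{1+j}.
$$
So $y/a_1\to0$ and $\max_a\beta_a\to0$ as $p\to\infty$, uniformly in $d$. Together with $\sum_a\beta_a=1$ this gives $\alpha_v\to1$ and $\xi_v\to1/\ee$, which proves~\eqref{ratio}.

Finally, the proportion of pairs in $S_d$ that generate a transitive group tends to~$1$ \cite{Dixon}. Counting connected hypermaps with weight $1/|\Aut|$ amounts to counting rooted ones. So the first assertion is the case $r=3$.
\end{proof}

\section{Computations}\label{compute}

In this section we make~\eqref{Frobp} and~\eqref{bad} explicit in some cases.

\subsection{Covers of degree $p$}
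For $d=p$ the only block consists of the hooks. Their characters satisfy
$$
\sum_\lambda\varepsilon_{\lambda/\emptyset}\,\chi_\lambda(\mu)\,\ee^{c_{\lambda/\emptyset}t}=\frac{\prod_j2\sinh(\mu^{j}t/2)}{2\sinh(t/2)},
$$
where the $\mu^j$ are the parts of $\mu$. This is the generating function behind Zagier's one-face formula~\cite{Zagier}, and $E_\emptyset(w;\mu)$ is its Laplace transform.

Put $\ell_i=\ell(\mu_i)$, and define $g$ by $\sum_i\ell_i=(r-2)p+2-2g$. Let $Q_i$ be the sum of the squares of the parts of $\mu_i$, and let $|\Aut\mu_i|$ be the product of the factorials of their multiplicities. The difference $H_0-H_0^{(p)}$ counts only connected covers, and~\eqref{bad} gives
\begin{align}
g=0:\quad&H_0-H_0^{(p)}=p^{r-3}\prod_{i=1}^r\frac{(\ell_i-1)!}{|\Aut\mu_i|},\label{g0}\\
g=1:\quad&H_0-H_0^{(p)}=\frac{p^{r-3}}{24}\prod_{i=1}^r\frac{(\ell_i-1)!}{|\Aut\mu_i|}\,\Bigl(\sum_{i=1}^r\ell_i(\ell_i+1)(Q_i-1)-(p^2-1)\bigl((r-2)p+2\bigr)\Bigr).\label{g1}
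\end{align}

If each $\mu_i$ has a single part greater than $1$, then~\eqref{g0} equals $p^{r-3}$. For $r=4$ this is the formula of Bouw--Osserman~\cite{BO}. Since~\eqref{g0} is positive, all genus zero data of prime degree are realized over the complex numbers. This is a case of the prime degree conjecture, recently proved in full by Song--Wen--Zhang~\cite{SWZ}, whose work also involves stable reduction.

For $p=5$ and the types $(4,1),(4,1),(2,2,1)$, formula~\eqref{g0} gives~$1$. Indeed, the two connected hypermaps are the Latt\`es maps attached to $2\pm\sqrt{-1}$, and exactly one of these isogenies becomes inseparable at a given place above~$5$. For $p=7$ and the types $(6,1),(6,1),(3,3,1)$, the connected hypermaps have total weight $12$. By~\eqref{g1}, those with bad reduction have weight~$9$.

For $d=p=3$ we have $\Pi_\emptyset=w^3-w$, and $\chi_{\emptyset,w}(1)^2=3$ at both critical points. By~\eqref{Frobp}, the generic curve of genus $\gamma\ge2$ in characteristic $3$ has $2\cdot12^{\gamma-1}$ \'etale covers of degree~$3$. Equivalently, its fundamental group has $12^\gamma$ homomorphisms to $S_3$. This agrees with the count $4^\gamma\cdot3^\gamma$ obtained from the ordinarity of the generic curve and of its \'etale double covers.

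\subsection{$l$-hypermaps}
As in~\cite{HY}, we give weight $n$ to each cycle of $\sigma_0$. We use the identity
$$
\sum_\rho n^{\ell(\rho)}\frac{\chi_\lambda(\rho)}{z_\rho}=\frac1{h_\lambda}\prod_{\square\in\lambda}(n+c(\square)).
$$
By~\eqref{dimension} and partial fractions, it gives
$$
\sum_\rho n^{\ell(\rho)}\frac{E_\kappa(w;\rho)}{z_\rho}=\frac{\prod_{\square\in\kappa}(n+c(\square))}{p\,h_\kappa}\Bigl(\frac{\Pi_\emptyset(n+w)}{\Pi_\kappa(w)}-1\Bigr).
$$
So by Theorem~\ref{residue}, the hypermaps with $\sigma_1$ of type $\mu$ and $\sigma_2$ of type $\nu$ that have bad reduction at $p$ are counted by the polynomial
\beq\label{lhyper}
\frac1{z_\mu z_\nu}\sum_{\kappa\vdash d-p}\ \prod_{\square\in\kappa}(n+c(\square))\;[w^{-1}]\,\frac{\Pi_\kappa(w)}{\Pi'_\kappa(w)}\bigl(\Pi_\emptyset(n+w)-\Pi_\kappa(w)\bigr)E_\kappa(w;\mu)E_\kappa(w;\nu).
\eeq
The case $\mu=(l,\dots,l)$ is that of $l$-hypermaps, in all genera at once.

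For example, take $l=3$, $d=6$ and $p=5$, with one face. Then $\kappa=(1)$ and
$$
\Pi_\kappa=w(w^2-1)(w^2-9),\qquad E_\kappa(w;(6))=\frac6{w^2-9},\qquad E_\kappa(w;(3,3))=\frac{18}{w(w^2-9)}.
$$
Formula~\eqref{lhyper} gives $2n^3+n$. In the notation of~\cite{HY}, the complex count is
$$
M_1^{[3]}(6;n)=\tfrac16(3n^5+25n^3+12n).
$$
The count in characteristic $5$ is therefore $\frac16(3n^5+13n^3+6n)$.

\end{document}
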